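\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand\mero{\dashrightarrow}
\newcommand\C{\mathbb C}
\newcommand\B{\mathbb B}
\newcommand\ord{\operatorname{ord}}
\newcommand\re{\operatorname{Re}}

\begin{document}
\title{ENTIRE CURVES ON SPECIAL MANIFOLDS:\\ A LOCAL-GLOBAL PRINCIPLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{130mm}
\scriptsize
{\bf Abstract}: Campana conjectured that a special manifold has zero Kobayashi pseudometric and contains a dense entire curve. Special manifolds are towers of fibrations whose fibres are orbifolds. We prove a local-global principle for all towers whose orbifold fibres are connected by chains of images of abelian varieties: a Zariski dense entire curve of the base which lifts locally to the top lifts globally, with approximation and interpolation. Nothing is assumed about the singular or multiple fibres.

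The conjecture follows for these towers in every dimension, in a strong form: each countable subset lies on an entire curve. In particular, it follows for a given manifold from the orbifold form of Lang's conjecture on coverings by abelian varieties. The conjecture is not proved in general, since the method does not reach fibres which have no such covering.
\end{minipage}
\end{center}

\tableofcontents

\section*{\bf Introduction}

A complex projective manifold $X$ is special if it has no fibration onto an orbifold of general type [C]. Conjecture III$_H$ of [C] says that these are exactly the manifolds whose Kobayashi pseudometric $d_X$ vanishes. Its later forms ([C11], [CW]) ask for an entire curve with dense image. The abelianity and orbifold additivity conjectures of [C] have recently been announced as theorems ([O1], [O2]). The conjecture on entire curves is recorded as open in [Iw].

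By orbifold additivity, a special manifold is a tower of fibrations whose orbifold fibres have $\kappa=0$ or $\kappa_+=-\infty$ ([C], \S 6). The problem therefore has two parts. One has to find entire curves in these fibres, and one has to climb the tower. The second part does not follow formally from the first. The curve chosen at one stage must meet the locus of multiple fibres of the later stages with suitable orders, in general at infinitely many points.

We carry out the second part whenever the orbifold fibres are connected by chains of images of abelian varieties. Such a tower is called {\bf abelian} (\ref{tower}). Rational and elliptic orbifold curves are allowed in the chains. All rectangles in $\C$ have their sides parallel to the axes.

\begin{thmA}
Let $f:X\to Z$ be a fibration between projective manifolds which admits an abelian tower. Let $U$ be $\C$ or an open rectangle, and let $g:U\to Z$ be holomorphic with Zariski dense image. If $g$ lifts to $X$ near every point of $U$, then $g$ lifts to $X$ on $U$.

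Moreover, let $\varphi$ be a lift of $g$ near a closed rectangle $K\subset U$. Let $(z_\nu)$ be distinct points of $U\setminus K$ without accumulation in $U$, let $\gamma_\nu$ be a germ of lift at $z_\nu$, and let $k_\nu\geq0$. The global lift can be chosen arbitrarily close to $\varphi$ on $K$, and with the same $k_\nu$-jet as $\gamma_\nu$ for every $\nu$.
\end{thmA}

\begin{thmB}
Let $X$ be a projective manifold.
\begin{enumerate}
\item[1.] Assume that $X$ admits an abelian tower over a point. Then $X$ is special, and every countable subset of $X$ lies on one entire curve. In particular $X$ contains a dense entire curve. The pseudometric $d_X$ and its infinitesimal form vanish identically.
\item[2.] Such a tower exists if the base of every nonconstant fibration $h:X\mero Y$ carries an $h$-orbifold abelian family (\ref{family}).
\end{enumerate}
\end{thmB}

Lang [La] conjectured that a variety which is not of general type is covered by images of abelian varieties. If $X$ is special, none of its orbifold bases is of general type, and the hypothesis of (2) is the orbifold version of Lang's prediction for these bases.

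The following earlier results are the closest to ours. Buzzard and Lu [BL] treated elliptic surfaces, and Campana and Winkelmann [CW] found dense entire curves in rationally connected manifolds. Approximation and interpolation for holomorphic curves were studied by Alarc\'on and Forstneri\v c [AF], and for smooth families of rationally connected manifolds in [RC]. The Oka property of $K3$ surfaces is announced in [O3], and local criteria for this property are given in [ADGWX]. What we add is the treatment of towers of any length, with orbifold fibres and arbitrary degenerations. Our class of manifolds is birationally invariant, and so contains the blow-ups of abelian varieties which are shown in [WZ] not to be Oka.

The analytic mechanism is borrowed from Oka theory. We use Gromov's composed sprays [Gr], the gluing of sprays as in [Fo], and Kusakabe's device [Ku] of applying Runge's theorem to the parameter of a spray on two disjoint sets. Avoiding sets of codimension two by general position is also standard for curves ([AF], [CW]).

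We fall short of the full conjecture. Voisin [Vo] expects Lang's prediction to fail for very general Calabi-Yau hypersurfaces, and our method then says nothing about them. We do not establish the covering property for all orbifolds with $\kappa_+=-\infty$ either.\\

The paper is organised as follows.

In \S 1 we define abelian towers, give examples, and show that they are special.

In \S 2 we show that local liftability is decided by finitely many jets. We work with liftability throughout, rather than with orders of contact. This avoids any choice of neat models, and any comparison between the orbifold bases of the successive stages.

In \S 3 we prove the main step: two liftable curves over the same curve of the base can be joined across any thin strip.

Theorem A is deduced in \S 4. In \S 5 we prove Theorem B and give unconditional applications, among them Conjectures III$_H$ and IV$'_H$ of [C] for abelian towers over a curve.

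The appendix constructs the quotient of a variety by an abelian family.

\section{\bf Abelian Towers}

\subsection{\bf Multiplicities}

Varieties are complex and irreducible. A {\bf fibration} is a dominant rational map between projective manifolds, with irreducible general fibre.

Let $h:X\mero Y$ be a fibration, and let $D$ be a prime divisor on some birational model of $Y$. Choose smooth models $X',Y'$ such that $D\subset Y'$ and $h':X'\to Y'$ is holomorphic. As in [C], let $m(h,D)$ be the smallest multiplicity in $h'^*D$ of a component mapped onto $D$. It does not depend on the models. Indeed, a divisor over $X'$ which dominates $D$ has its centre on one of these components, so its multiplicity is at least as large. We put
$$\Delta(h):=\sum_{D\subset Y}(1-1/m(h,D))\,D.$$

\subsection{\bf Orbifold Families and Chains}

\begin{definition}\label{family}
An {\bf abelian family} on $Y$ consists of an abelian scheme $A\to S$ over a smooth quasi-projective variety, and a dominant rational map $a:A\mero Y$ which is nonconstant on the general fibre $A_s$.

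It is {\bf $h$-orbifold} if, for every prime divisor $E\subset A$ dominating $S$, the restriction of $\ord_E$ to $\C(Y)$ is either trivial, or equal to $e\cdot\ord_D$ with $e$ divisible by $m(h,D)$.
\end{definition}

Recall that a nontrivial restriction of $\ord_E$ is always a multiple of some $\ord_D$. The definition is birationally invariant, and we may shrink $S$. If $h$ is birational, every abelian family is $h$-orbifold.

\begin{definition}\label{connected}
A fibration $q:Y\mero Z$ is {\bf $h$-connected} if there exist:
\begin{enumerate}
\item[a.] $h$-orbifold abelian families $a_j:A_j\mero Y$, $1\leq j\leq\ell$, such that $q\circ a_j$ is constant on the general fibre of $A_j\to S_j$;
\item[b.] a variety $T$ and dominant rational maps $(u_j,u'_j):T\mero A_j\times_{S_j}A_j$, with $a_j\circ u'_j=a_{j+1}\circ u_{j+1}$ for $j<\ell$,
\end{enumerate}
such that $(a_1\circ u_1,\,a_\ell\circ u'_\ell)$ dominates the main component of $Y\times_ZY$.
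\end{definition}

\begin{definition}\label{tower}
An {\bf abelian tower} for $f:X\to Z$ is a factorisation of $f$ into fibrations
$$X=X_r\mero X_{r-1}\mero\dots\mero X_0=Z$$
such that each $q_i:X_i\mero X_{i-1}$ is $h_i$-connected, where $h_i:X\mero X_i$ is the composed map.
\end{definition}

\begin{examples}\label{ex}
The fibration $q:Y\to Z$ is $h$-connected in the following cases.
\begin{enumerate}
\item[1.] Its general fibre $C$ is a curve, and $(K_Y+\Delta(h))\cdot C\leq0$.
\item[2.] $h$ is the identity, and the geometric generic fibre of $q$ has positive dimension and is rationally connected or dominated by an abelian variety.
\end{enumerate}
\end{examples}

{\bf Proof:} In (1), the geometric generic fibre is either a curve of genus one without orbifold points, or a rational curve. In the latter case the multiplicities are at most two in number, or form one of the lists
$$(2,2,m),\ (2,3,3),\ (2,3,4),\ (2,3,5),\ (2,3,6),\ (2,4,4),\ (3,3,3),\ (2,2,2,2).$$
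In each case there is a finite cover by a rational or elliptic curve, with ramification indices divisible by the multiplicities. After a further double cover it is elliptic. Spreading it out over a finite cover of an open subset of $Z$ gives an $h$-orbifold family, and $\ell=1$ works.

In (2), spread out the dominating abelian variety, or a family of rational curves through two general points, composed with a map from an elliptic curve onto $\mathbb P^1$. Again $\ell=1$ works. $\square$\\

Longer chains come from the next statement, which is proved in the appendix.

\begin{proposition}\label{quot}
Let $a:A\mero Y$ be an $h$-orbifold abelian family. There is a fibration $q:Y\mero Y_1$, with $\dim Y_1<\dim Y$, which is $h$-connected by means of copies of $a$.
\end{proposition}

\subsection{\bf Abelian Towers are Special}

\begin{proposition}\label{special}
If $X$ admits an abelian tower over a point, then $X$ is special.
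\end{proposition}

{\bf Proof:} Suppose that $X\mero W$ is a fibration of general type, with $p:=\dim W>0$. Consider the rational $m$-canonical forms $\eta$ on $W$ whose pull-backs are regular sections of $(\Omega^p_X)^{\otimes m}$. By [C], \S 1, for a suitable $m$ the field $\C(W)$ is algebraic over the field generated by their ratios.

We show by descending induction on $i$ that $\C(W)\subset\C(X_i)$. This is absurd for $i=0$.

Assume the inclusion for $i$, and let $a:A\mero X_i$ be one of the families for $q_i$. By Lemma \ref{lift} below, $a$ lifts locally to $X$ outside a subset of codimension two. So the tensors $a^*\eta$ are regular on $A$.

The bundle $\Omega^1_A|_{A_s}$ is an extension of trivial bundles. Hence $(\Omega^p_A)^{\otimes m}|_{A_s}$ has a filtration with trivial quotients. For general $s$, two nonzero forms $\eta,\eta'$ give nonzero sections of this bundle which are proportional over $\C(A_s)$. Projecting to the first quotient in which they do not vanish, we see that their ratio is constant on $A_s$.

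Thus $\eta/\eta'$ is constant along chains, and belongs to $\C(X_{i-1})$. This field is algebraically closed in $\C(X)$, so it contains $\C(W)$. $\square$

\section{\bf Liftable Curves}

In this section $h:X\to Y$ is a holomorphic fibration. A holomorphic map from a complex manifold to $Y$ is {\bf liftable} at a point if its germ there factors through $h$. It is called liftable if this holds at every point. The condition is open, and is automatic at points mapped to regular values of $h$.

Congruences between maps are understood in local coordinates on the target. We denote by $\B$ a small ball about the origin of some $\C^d$.

\subsection{\bf Deformations}

\begin{lemma}\label{deform}
Let $p:M\to Z$ be a holomorphic map of complex manifolds, and let $F$ map a neighbourhood of a closed rectangle $P$ holomorphically to $M$. Assume that $p$ is a submersion at $F(z_0)$, with $z_0\in P$. Let $v_1,\dots,v_d\in\ker dp_{F(z_0)}$, and let $\Pi$ be a polynomial with $\Pi(z_0)\neq0$.

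There are a neighbourhood $V$ of $P$ and a holomorphic map $G:V\times\B\to M$ with
$$G(z,0)=F(z),\quad p(G(z,c))=p(F(z)),\quad \partial_{c_i}G(z_0,0)=v_i,\quad G\equiv F \bmod \Pi.$$
\end{lemma}

{\bf Proof:} By Siu's theorem [Si], a Stein submanifold of a complex manifold has a Stein neighbourhood. Take one for the graph of $F$ in $\C\times M$. The vector fields killed by $dz$ and $dp$ form a coherent sheaf there, which is a subbundle near $(z_0,F(z_0))$. By Cartan's Theorem A it has global sections $\xi_i$ with value $v_i/\Pi(z_0)$ at this point. Starting from $(z,F(z))$, follow successively the flows of the $\xi_i$ for the times $\Pi(z)c_i$. $\square$\\

We shall often use the following consequence.

\begin{corollary}\label{generic}
Let $p:M\to Z$ be a holomorphic fibration, and $H\subset M$ a proper Zariski closed subset. Let $F$ be defined near $P$, with $p\circ F$ Zariski dense. Then $F$ can be approximated near $P$ by maps not contained in $H$, without changing $p\circ F$ or finitely many given jets.
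\end{corollary}

{\bf Proof:} Let $\Pi$ vanish to high order at the points where jets are given. Choose $z_0$, not a zero of $\Pi$, such that the fibre of $p$ through $F(z_0)$ is smooth, irreducible and not contained in $H$. Apply \ref{deform} to a basis of its tangent space, and take $G(\cdot,c)$ for a small general $c$. $\square$

\subsection{\bf Finite Determinacy}

The next lemma is the usual Newton--Tougeron argument.

\begin{lemma}\label{newton}
Let $\gamma$ map a neighbourhood of a closed rectangle $P$ to $X$, with $h\circ\gamma$ not contained in the set of critical values of $h$. There is a holomorphic function $\delta\not\equiv0$ near $P$ with the following properties.
\begin{enumerate}
\item[1.] Let $z_1\in P$ and $k\geq1$. A germ $G(z,c)$ at $(z_1,0)$ with $G\equiv h\circ\gamma \bmod (z-z_1)^k\delta^2$ has a lift congruent to $\gamma$ modulo $(z-z_1)^k$.
\item[2.] Let $P'$ be a closed rectangle in the interior of $P$. If $F\equiv h\circ\gamma\bmod\delta^2$ on $P$, and $F$ is close enough to $h\circ\gamma$ on $P$, then $F$ has a lift near $P'$ which is as close to $\gamma$ as we wish.
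\end{enumerate}
\end{lemma}

{\bf Proof:} The bundles $\gamma^*T_X$ and $(h\circ\gamma)^*T_Y$ are trivial near $P$. Extend frames of them to vector fields on Stein neighbourhoods of the two graphs. Their flows give coordinates $(z,x)$ and $(z,y)$ in which the graphs are $x=0$ and $y=0$.

Among the $x$-coordinates choose $\dim Y$ for which the Jacobian matrix $J(z)$ of $h$ at $x=0$ has determinant $\delta\not\equiv0$, and set the others equal to zero. Then
$$h(z,\delta v)=\delta Jv+\delta^2Q(z,v),$$
with $Q$ holomorphic and $Q=O(|v|^2)$. Let $J^\sharp$ be the adjugate of $J$. By the implicit function theorem, the equation $v=J^\sharp(\theta-Q(z,v))$ has a holomorphic solution $v(z,\theta)$ for $z$ near $P$ and $\theta$ small, with $v(z,0)=0$. It satisfies
$$h(z,\delta\, v(z,\theta))=\delta^2\theta .$$
For (1), substitute $\theta=G/\delta^2$, which is divisible by $(z-z_1)^k$. For (2), substitute $\theta=F/\delta^2$, which is small near $P'$ by the maximum principle. $\square$

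\begin{lemma}\label{stable}
Let $B\subset Y$ be Zariski closed and contain the critical values of $h$. Let $F$ be liftable near $P$ and not contained in $B$, and let $P'$ be a closed rectangle in the interior of $P$.

There are $\varepsilon>0$ and finitely many jets of $F$, at points of $P'$, with the following property. Every holomorphic map on the interior of $P$ which is $\varepsilon$-close to $F$ and has these jets is liftable at all points of $P'$, and is not contained in $B$.
\end{lemma}

{\bf Proof:} The set $P'\cap F^{-1}(B)$ is finite. Let $z_1$ be one of its points. Choose a holomorphic function $b$ near $F(z_1)$, vanishing on $B$, such that $b\circ F$ has a zero of finite order $\mu$ at $z_1$. Choose a small closed disc about $z_1$ containing no other zero.

Let $F'$ be close to $F$, with the same jet of high order at $z_1$. By Rouch\'e's theorem $b\circ F'$ has $\mu$ zeros in the disc, and they are all at $z_1$. On the part of $P'$ outside these discs, $F'$ avoids $B$ by continuity. At $z_1$ itself $F'$ is liftable, by \ref{newton}(1) applied to a local lift of $F$. $\square$

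\subsection{\bf Orbifold Families Lift in Codimension One}

\begin{lemma}\label{lift}
Let $a:A\mero Y$ be $h$-orbifold. After shrinking $S$, there is a Zariski closed subset $N\subset A$, of codimension at least two in every fibre $A_s$, outside which $a$ is holomorphic and liftable.
\end{lemma}

{\bf Proof:} The points where $a$ is undefined or takes a critical value of $h$ lie in a proper Zariski closed subset. So it suffices to treat a Zariski general point of each prime divisor $E$ of this subset which dominates $S$. Such an $E$ does not dominate $Y$. Thus $\ord_E$ restricts to $e\cdot\ord_D$, and $m:=m(h,D)$ divides $e$.

Take models $h':X'\to Y'$ as in \S 1.1, dominating $X$ and $Y$. Let $D'$ be a component of $h'^*D$ of multiplicity $m$ which is mapped onto $D$. Near a general point of $D'$, the map $h'$ has the form
$$(x_1,\dots,x_n)\mapsto(y_1,\dots,y_p)=(x_1^m,x_2,\dots,x_p).$$
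The map $A\mero Y'$ is holomorphic at a general point of $E$, and sends it to a general point of $D$. There $y_1\circ a$ is a unit times the $e$-th power of an equation of $E$. It therefore has a holomorphic $m$-th root, which gives the lift. $\square$

\section{\bf Patching Across a Strip}

\subsection{\bf Statement}\label{setting}

We fix holomorphic fibrations $h:X\to Y$ and $q:Y\to Z$, with $q$ being $h$-connected, and a Zariski dense holomorphic map $g:U\to Z$. Put $d:=\dim Y-\dim Z$. Let $B\subset Y$ be the union of the critical values of $h$ and the critical points of $q$.

A holomorphic map $F$ from a connected open subset of $U$ to $Y$ is {\bf good} if $q\circ F=g$, if $F$ is liftable, and if its image is not contained in $B$.

\begin{proposition}\label{patch}
Let $P\subset U$ be a closed rectangle, crossed by the strip $x_-\leq\re z\leq x_+$, where $x_-<x_+$. Let $F^-$ be good near $P\cap\{\re z\leq x_+\}$, and let $F^+$ be good near $P\cap\{\re z\geq x_-\}$.

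There is a good map near $P$ which is arbitrarily close to $F^-$ on $P\cap\{\re z\leq x_-\}$ and to $F^+$ on $P\cap\{\re z\geq x_+\}$, and which has the same jets as these maps, of any given order, at finitely many given points of these two sets.
\end{proposition}

The two maps are not assumed to be close to each other on the strip. The same statement holds for horizontal strips.

\subsection{\bf Proof of Proposition \ref{patch}}

We use the data of \ref{connected}. Shrink each $S_j$ so that Lemma \ref{lift} holds, with exceptional set $N_j$, so that $q\circ a_j$ comes from a morphism $S_j\to Z$, and so that the Lie algebra of $A_j/S_j$ is a trivial bundle $S_j\times\C^{e_j}$. For $w\in\C^{e_j}$, the translation $u\mapsto u+\exp w$ is then an analytic automorphism of $A_j$ over $S_j$.

Shrink $T$ so that the $u_j,u_j'$ are morphisms, $a_j$ is a holomorphic submersion at their values, and the points $a_j(u_j)$, $a_j(u'_j)$ lie outside $B$. By dominance, some locally closed subvariety $T'\subset T$ is a finite \'etale cover of a dense Zariski open subset $\Omega$ of the main component of $Y\times_ZY$.\\

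{\bf Step 1: the two ends.} Choose $z_0\in P$ in the open strip such that $F^\pm(z_0)\notin B$, the fibre $Y_0:=q^{-1}(g(z_0))$ is smooth and irreducible, and $\Omega$ meets $Y_0\times Y_0$. This is possible because $g$ is Zariski dense.

Apply \ref{deform} to $q$, to $F^\pm$, and to bases of the tangent spaces of $Y_0$. Take $\Pi$ vanishing to high order at the points where jets are prescribed, and at the finitely many points of the relevant closed rectangle which $F^\pm$ maps into $B$. We obtain families $G^\pm(z,c)$ over $g$, with $c\in\B\subset\C^d$.

By \ref{newton}(1), $G^\pm$ is liftable at each point $(z,0)$ with $z$ in that rectangle. After shrinking its domain it is therefore liftable everywhere. So for any small holomorphic function $c(z)$, the map $G^\pm(z,c(z))$ is liftable and has the prescribed jets.

The pairs $(G^-(z_0,c^-),G^+(z_0,c^+))$ fill an open subset of $Y_0\times Y_0$. Replace $F^\pm$ by $G^\pm(\cdot,c^\pm)$ for suitable small constants $c^\pm$, and recentre the balls. We may thus assume that $(F^-,F^+)(z_0)\in\Omega$.\\

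{\bf Step 2: a holomorphic chain.} Fix an open rectangle $D\supset P$, so close to $P$ that $G^\pm$ are defined over neighbourhoods of the corresponding parts of $\overline D$. In the strip, only finitely many points of $\overline D$ are mapped outside $\Omega$ by $(F^-,F^+)$. Choose a narrower closed vertical strip whose intersection $R$ with $\overline D$ contains none of them.

Since $R$ is simply connected, $(F^-,F^+)$ lifts to $T'$ near $R$. We get holomorphic maps $u_j(z),u'_j(z)$ to $A_j$, and maps
$$y_0=F^-,\ y_1,\ \dots,\ y_\ell=F^+,\qquad y_{j-1}=a_j(u_j),\quad y_j=a_j(u'_j).$$
They all lie over $g$. Again by simple connectedness, $u'_j=u_j+\exp w_j$ for a holomorphic map $w_j$ from a neighbourhood of $R$ to $\C^{e_j}$.

Fix $z_1\in R$. At $u_j(z_1)$, the differentials of the two maps
$$u\mapsto a_j(u),\qquad u\mapsto a_j(u+\exp w_j(z_1))$$
send the tangent space of the fibre of $A_j\to Z$ onto tangent spaces of the fibre of $q$. A general $d$-dimensional subspace is mapped isomorphically by both. Apply \ref{deform} to $A_j\to Z$ and a basis of such a subspace. This gives a family $u_j(z,c)$ over $g$, with $c\in\B\subset\C^d$. Put
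$$G_j(z,c,w):=a_j\big(u_j(z,c)+\exp w\big)\qquad(1\leq j\leq\ell,\ \ w\in\C^{e_j}).$$
This map lies over $g$. It is holomorphic and liftable outside the analytic set
$$N'_j:=\{(z,c,w):\ u_j(z,c)+\exp w\in N_j\}.$$
For fixed $(z,c)$ this set has codimension at least two in $\C^{e_j}$. So $N'_j$ has codimension at least two.

Put also $G_0:=G^-$ and $G_{\ell+1}:=G^+$; these do not depend on a variable $w$. For all but finitely many $z\in R$, each of the maps
$$c\mapsto G_0(z,c),\quad G_j(z,c,0),\quad G_j(z,c,w_j(z)),\quad G_{\ell+1}(z,c)$$
is a local isomorphism at $c=0$ onto the fibre of $q$. Narrowing the strip again, we may assume this for all $z\in R$.\\

{\bf Step 3: the gluing equations.} Cover $D$ from left to right by open rectangles $W_0,\dots,W_{\ell+1}$ of the same height as $D$. Choose them so that only consecutive ones meet, and so that the overlaps $C_j:=W_j\cap W_{j+1}$ have disjoint closures contained in $R$. Then $W_1,\dots,W_\ell$ lie in $R$.

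We look for a map which on $W_j$ has the form $G_j(z,c_j(z),\phi_j(z))$, with $\phi_j$ omitted for $j=0,\ell+1$. The matching conditions involve $\phi_j$ only through its restriction to $C_{j-1}\cup C_j$. Writing $H^\infty$ for bounded holomorphic functions, we therefore introduce the Banach spaces
$$\mathcal E:=\bigoplus_{j=0}^{\ell+1}H^\infty(W_j)^d,\qquad
\mathcal F:=\bigoplus_{j=1}^{\ell}H^\infty(C_{j-1}\cup C_j)^{e_j},\qquad
\mathcal M:=\bigoplus_{j=0}^{\ell}H^\infty(C_j)^d.$$
Let $\phi^0\in\mathcal F$ be given by $\phi^0_j=0$ on $C_{j-1}$ and $\phi_j^0=w_j$ on $C_j$. For $c=0$ and $\phi=\phi^0$, both formulas on $C_j$ give $y_j$.

For $z\in\overline{C_j}$, let $\kappa_{j,z}$ be the local inverse of $c\mapsto G_{j+1}(z,c,0)$. It is a coordinate on the fibre of $q$ near $y_j(z)$. Define, on $C_j$,
$$\Psi_j(c,\phi):=\kappa_{j,z}\big(G_{j+1}(z,c_{j+1},\phi_{j+1})\big)-\kappa_{j,z}\big(G_j(z,c_j,\phi_j)\big).$$
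Then $\Psi$ is a holomorphic map from a neighbourhood of $(0,\phi^0)$ in $\mathcal E\times\mathcal F$ to $\mathcal M$, and $\Psi(0,\phi^0)=0$. Its partial derivative in $c$ at this point is
$$L(c)=(c_{j+1}-M_jc_j)_j,$$
where $M_j$ is an invertible holomorphic matrix near $\overline{C_j}$.

The $M_j$ define a holomorphic vector bundle on a rectangle containing $\overline D$, and this bundle is trivial. So there are invertible holomorphic matrices $\Lambda_j$ near $\overline{W_j}$ with $\Lambda_{j+1}=M_j\Lambda_j$. In these frames $L$ is the operator of the additive Cousin problem. That problem is solved with bounds, by cutting off in $\re z$ and applying the Cauchy--Green operator on $D$. Hence $L$ has a bounded right inverse $L'$.

For $t\in\C^d$ put $\Lambda t:=(\Lambda_jt)_j\in\ker L$. Apply the implicit function theorem to
$$\Psi(\Lambda t+L'm,\ \phi)=0,\qquad m\in\mathcal M.$$
We get a holomorphic solution $m(t,\phi)$ near $(0,\phi^0)$, and both $m$ and $\partial_tm$ vanish at that point. Put $c(t,\phi):=\Lambda t+L'm(t,\phi)$. On a small neighbourhood $\mathcal U$ of $(0,\phi^0)$, the functions $c_j$ are as small as we wish, and the matrix $\partial_tc_j(z)$ is invertible for every $z\in W_j$.\\

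{\bf Step 4: Runge approximation and general position.} The closed rectangles $\overline{C_{j-1}}$ and $\overline{C_j}$ are disjoint. By Runge's theorem there are polynomial maps $p_j:\C\to\C^{e_j}$ which approximate $0$ on the first and $w_j$ on the second. Choose them so that $(t,p+b)\in\mathcal U$ for all small $t$ and all small constants $b=(b_j)$, $b_j\in\C^{e_j}$. The $p_j$ may be very large on the rest of $W_j$, but this has no effect on Step 3.

Write $c_j(z;t,b)$ for the resulting solutions. For $1\leq j\leq\ell$, the map
$$(z,t,b)\mapsto\big(z,\ c_j(z;t,b),\ p_j(z)+b_j\big),\qquad z\in W_j,$$
is a submersion, because $\partial_tc_j$ is invertible. The inverse image of $N'_j$ thus has codimension at least two. Since $z$ is a single variable, its projection to the space of parameters $(t,b)$ has measure zero.

Choose $(t,b)$ outside these $\ell$ null sets. The maps $G_j(z,c_j,p_j+b_j)$ are then holomorphic and liftable on the whole of $W_j$, and they agree on the overlaps. They define a liftable map $F:D\to Y$ over $g$.

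On $W_0$ and $W_{\ell+1}$ it is $G^-(z,c_0(z))$ and $G^+(z,c_{\ell+1}(z))$. By Step 1 it has the required approximation and interpolation properties. In particular it is not contained in $B$. $\square$

\section{\bf The Local-Global Principle}

\subsection{\bf One Stage}

We keep the notation of \S\ref{setting}.

\begin{proposition}\label{onestage}
Assume that $g$ lifts to $X$ near every point of $U$. Let $F_0$ be good near a closed rectangle $P_0$. Suppose that finite jets of good germs are prescribed at the points of a closed discrete set $\Sigma\subset U$, those at points of $P_0$ being jets of $F_0$. Then there is a good map $U\to Y$ which has these jets and is arbitrarily close to $F_0$ on $P_0$.
\end{proposition}

{\bf Proof:} Good germs exist at every point. Indeed, by \ref{generic} we can move a local lift of $g$ to $X$ out of $h^{-1}(B)$, and then project it to $Y$.

Let $Q\subset U$ be a closed rectangle. We claim that there is a good map near $Q$ with the prescribed jets on $\Sigma\cap Q$. Cover $Q$ by finitely many discs carrying good maps, in such a way that each point of $\Sigma\cap Q$ lies in only one disc, which carries the prescribed germ. Subdivide $Q$ into small rectangles, each contained in one of the discs, by interior lines avoiding $\Sigma$. Join the maps along each row by \ref{patch}, using thin strips which avoid $\Sigma$. Then join the rows in the same way. This proves the claim.

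Now let $F$ be good near a closed rectangle $P$, with the prescribed jets, and move one side of $P$ outwards. This adds a rectangle $Q$. Join $F$ to a good map near $Q$ given by the claim, across a thin strip lying just outside $P$. The new map approximates $F$ on $P$, keeps any finite number of its jets there, and has the prescribed jets on $Q$. Four such operations take us from $P$ to any larger rectangle.

Exhaust $U$ by closed rectangles $P_0\subset P_1\subset\cdots$, each in the interior of the next. We obtain good maps $F_n$ near $P_n$, with $F_{n+1}$ as close to $F_n$ on $P_n$ as we wish.

Once $F_n$ is chosen, Lemma \ref{stable} for $P_{n-1}\subset P_n$ gives a number $\varepsilon_n$ and finitely many jets. Keep these jets at all later steps. Choose the later errors with sum less than $\min(\varepsilon_n,2^{-n})$ on $P_n$. The $F_n$ then converge locally uniformly to a map over $g$ with the prescribed jets, and this map is good by \ref{stable}. $\square$

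\subsection{\bf Proof of Theorem A}

We first enlarge the sequence $(z_\nu)$ so that the points $\gamma_\nu(z_\nu)$ are Zariski dense in $X$. If $k$ is a countable field of definition of $f$, then $g(z)$ is generic over $k$ for all but countably many $z$. So we can add points $z$ leaving every compact subset of $U$, and points of $X$ above $g(z)$, each generic over the field generated by the preceding ones. These points are Zariski dense in $X$. Since $f$ is a submersion at each of them, a local lift of $g$ passes through it.

Next modify $X_1,\dots,X_r$ successively so that all the $q_i$ are holomorphic. By \ref{generic} we may assume that $\varphi$ and the $\gamma_\nu$ are not contained in the centre of the modification of $X$. They then lift to the new model, and it is enough to prove the theorem there.

Choose closed rectangles $K_0\supset K_1\supset\dots\supset K_r=K$, each in the interior of the preceding one. Take $K_0$ inside the domain of $\varphi$ and containing no $z_\nu$. We construct, by induction on $i$, maps $g_i:U\to X_i$ with $g_0=g$ and $q_i\circ g_i=g_{i-1}$, such that:
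\begin{enumerate}
\item[a.] $g_i$ lifts to $X$ near every point;
\item[b.] at each $z_\nu$ it has a lift with the same $k_\nu$-jet as $\gamma_\nu$;
\item[c.] near $K_i$ it has a lift which is close to $\varphi$.
\end{enumerate}
Condition (b) implies that $g_i$ is Zariski dense.

Suppose that $g_{i-1}$ is constructed. We are in the situation of \S\ref{setting}, with $h_i,q_i,g_{i-1}$ in place of $h,q,g$. By \ref{generic} we may assume that the lifts in (b) and (c) have good projections to $X_i$.

Apply \ref{onestage} to these projections, with $P_0=K_{i-1}$. At $z_\nu$, prescribe the jet required by \ref{newton}(1) for $k=k_\nu+1$. On $K_{i-1}$, prescribe the finitely many jets and the closeness required by \ref{newton}(2) for $P'=K_i$. The resulting map $g_i$ is good, which gives (a). Lemma \ref{newton} gives (b) and (c).

Since $h_r$ is the identity, $g_r$ is the required lift. $\square$

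\section{\bf Geometric Consequences}

\subsection{\bf Proof of Theorem B}

(1) Specialness is Proposition \ref{special}. Apply Theorem A with $Z$ a point, $U=\C$ and $z_\nu=\nu$, taking for $K$ a small rectangle containing no integer. Any sequence of finite jets in $X$ is then realised by a single entire curve. All the assertions follow.

(2) Start with $h=id_X$. Whenever we have reached a fibration $h:X\mero Y$ with $\dim Y>0$, the hypothesis and Proposition \ref{quot} give an $h$-connected fibration $Y\mero Y_1$ with $\dim Y_1<\dim Y$. The process ends at a point. $\square$

\subsection{\bf Higher Kodaira Dimensions}

The higher Kodaira dimensions $\kappa^{(0)}=\kappa,\ \kappa^{(1)},\dots$ of [C], \S 3, are obtained by iterating the Iitaka fibration on the successive orbifold bases.

\begin{corollary}
The conclusions of Theorem B(1) hold if $X$ is a tower over a point whose general orbifold fibres are all curves not of general type. This is the case if $n=\dim X$ and
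$$\kappa^{(j)}(X)=n-1-j\quad(0\leq j\leq n-2),\qquad \kappa^{(n-1)}(X)\leq0.$$
\end{corollary}

{\bf Proof:} Each stage is covered by \ref{ex}(1). Under the numerical assumption, each orbifold Iitaka fibration has as general fibre an orbifold curve of canonical degree zero, and the last base is an orbifold curve not of general type. $\square$

\subsection{\bf Lifting Along Special Fibrations}

\begin{corollary}\label{fibres}
Let $f:X\to Z$ be a fibration. Assume that its geometric generic fibre is rationally connected, or dominated by an abelian variety, or special of dimension at most two. Then $f$ admits an abelian tower. A Zariski dense entire curve in $Z$ therefore lifts to $X$ if and only if it lifts locally.
\end{corollary}

{\bf Proof:} By \ref{ex} only the case of special surfaces remains. A projective surface which is not of general type is birational to an abelian surface, or is covered by rational or elliptic curves. This follows from the classification of surfaces, together with the theorem of Bogomolov and Mumford [MM] for $K3$ surfaces.

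Spreading out, we get an abelian family on $X$ whose members lie in the fibres of $f$. By \ref{quot} it gives an $id_X$-connected fibration $h:X\mero Y$ over $Z$, with $\dim Y-\dim Z\leq1$.

If this difference is zero we are done. Otherwise pass to holomorphic models. For general $z$, the restriction of $\Delta(h)$ to the curve $Y_z$ is the orbifold divisor of $X_z\to Y_z$. This orbifold curve is not of general type, because $X_z$ is special. So $Y\to Z$ is $h$-connected by \ref{ex}(1). $\square$\\

The corollary applies to fibrations in $K3$ or Enriques surfaces with multiple fibres which are not divisible, such as those of [BCJW]. No \'etale cover of $X$ removes these multiple fibres.

\subsection{\bf The Kobayashi Pseudometric}

\begin{corollary}
Let $f:X\to C$ be a fibration onto a curve which admits an abelian tower. The following are equivalent:
\begin{enumerate}
\item[1.] $\deg(K_C+\Delta(f))\leq0$;
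\item[2.] $X$ is special;
\item[3.] $d_X\equiv0$;
\item[4.] $X$ contains a Zariski dense entire curve;
\item[5.] every countable subset of $X$ lies on an entire curve.
\end{enumerate}
If they fail, then $d_X=f^*\rho$, where $\rho$ is the hyperbolic distance of the orbifold $(C/\Delta(f))$.
\end{corollary}

{\bf Proof:} If (1) holds, then by \ref{ex}(1) the tower extends down to a point. Theorem B gives the other four properties.

Assume that (1) fails. For any holomorphic disc $u$ in $X$ with $f\circ u$ nonconstant, the map $f\circ u$ has order at least $m$ above a point of multiplicity $m$. So the pull-back of the orbifold hyperbolic metric is continuous, and the Ahlfors--Schwarz lemma gives $d_X\geq f^*\rho$. Hence (3), (4) and (5) fail. Property (2) fails by definition.

Let $g$ be the uniformising map of the orbifold. We regard it as defined on an open rectangle, by the Riemann mapping theorem. It has order exactly $m$ above a point of multiplicity $m$, and so it lifts locally to $X$.

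Let $x,x'$ lie in two distinct smooth fibres. Choose $z,z'$ above $f(x),f(x')$, at hyperbolic distance $\rho(f(x),f(x'))$. By Theorem A, $g$ has a lift with values $x,x'$ at $z,z'$. Thus $d_X(x,x')\leq\rho(f(x),f(x'))$, and this extends to all pairs by continuity. $\square$\\

This proves Conjectures III$_H$ and IV$'_H$ of [C] for these manifolds. The case where the fibres of $f$ are abelian varieties is due to Buzzard and Lu (see [C], \S 9).

\subsection{\bf The Remaining Cases}

The abelian families enter the proof of Theorem A only through Proposition \ref{patch}. The existence of dense entire curves on all special projective manifolds would therefore follow from orbifold additivity and a positive answer to the next question, which concerns one stage of the tower and one compact rectangle.

\begin{question}
Does Proposition \ref{patch} hold whenever the general orbifold fibre of $q:(Y/\Delta(h))\to Z$, on a sufficiently high model, has $\kappa=0$ or $\kappa_+=-\infty$?
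\end{question}

\section{\bf Appendix: The Quotient by an Abelian Family}

We prove Proposition \ref{quot}. It is a birational variant of Campana's quotient by a covering family ([C], \S 12). We include the argument because we need chains all of whose links are generic.

Let $k\subset\C$ be a countable algebraically closed field of definition for $a$, and let $y_0\in Y$ be generic over $k$. A {\bf generic chain} from $y_0$ is constructed as follows. Given $y_{j-1}$, choose a generic point $u_j$ of a component of $a^{-1}(y_{j-1})$. Then choose a generic point $u'_j$ of the fibre of $A\to S$ through $u_j$, and put $y_j:=a(u'_j)$. Each point is chosen generic over the field generated by $k$ and all previous choices. Then $(u_j,u'_j)$ is $k$-generic in $A\times_SA$, and $y_j$ is $k$-generic in $Y$.

Let $V_j$ be the locus of $y_j$ over the algebraic closure of $k(y_0)$. It contains the image of the fibre through $u_j$, and so $V_{j-1}\subset V_j$. Choose a chain, of length $\ell$, for which $s:=\dim V_\ell$ is maximal. Then $s\geq1$, and every generic continuation of this chain ends in $V_\ell$.

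Let $R\subset Y\times Y$ be the locus of $(y_0,y_\ell)$ over $k$. For $k$-generic $y$, the fibre $R(y)$ has pure dimension $s$, and its components are conjugate over $k(y)$.

Let $V'$ be a component of $R(y_\ell)$. Conjugating our chain over $k$, we find a generic chain from $y_\ell$ which ends at a generic point of $V'$. We can take it independent of the first chain over the algebraic closure of $k(y_\ell)$. It is then a generic continuation of the first, so that $V'\subset V_\ell$. By dimension,
$$R(y_\ell)=V_\ell\ni y_\ell .$$
Hence, for every $k$-generic $y$, the fibre $R(y)$ is irreducible and contains $y$. In particular $R(y_0)=V_\ell=R(y_\ell)$.

Let $q:Y\mero Y_1$ send $y$ to the Chow point of $R(y)$, where $Y_1$ is a smooth model of the image. Since $y_\ell$ is generic in $R(y_0)$, the map $q$ is constant on $R(y_0)$. Conversely, a $k$-generic point $y$ with $q(y)=q(y_0)$ lies in $R(y)=R(y_0)$. So the general fibre of $q$ is irreducible of dimension $s$, and $R$ is the main component of $Y\times_{Y_1}Y$.

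The image of the first link lies in $R(y_0)$. Thus $q\circ a$ is constant on the general fibre of $A\to S$. Finally, take for $T$ the locus over $k$ of $(u_1,u'_1,\dots,u_\ell,u'_\ell)$. It has the properties required in \ref{connected}. $\square$

\end{document}
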